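\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sub}{\subseteq}
\newcommand{\per}{\sigma_{\rm per}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The peripheral spectrum of a positive operator]{The peripheral spectrum of a positive operator on a Banach lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47B65, 47A10, 46B42, 47D06}

\keywords{Banach lattice; positive operator; peripheral spectrum; cyclicity; Huijsmans--de Pagter problem; free Banach lattice}

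\begin{document}

\begin{abstract}
The peripheral spectrum of every positive operator on a Banach lattice is shown to be cyclic. This solves a long-standing problem of Perron--Frobenius theory, and the method also solves the corresponding problem for positive semigroups. In addition, a stochastic operator on $\ell_1$ is constructed which has spectrum $\{1\}$ and is not the identity, so that a question of C.B.~Huijsmans and B.~de Pagter has a negative answer. Finally, free Banach lattices are used to characterize the operators on Banach spaces that extend to a positive operator with the same spectral radius whose peripheral spectrum is not a whole circle.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the restrictions that positivity imposes on the spectrum of an operator. A.~Avil\'es, J.~Rodr\'{\i}guez and P.~Tradacete \cite{ART} associated to every Banach space~$E$ a free Banach lattice $FBL[E]$ containing~$E$. By its universal property, any operator on~$E$ extends to a lattice homomorphism on~$FBL[E]$ with the same spectral radius (the spectrum of this extension is studied in~\cite{GK}). Thus every operator is the restriction of a positive one. The spectrum usually grows in the process, and one would like to know how much of this growth is forced by positivity.

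In finite dimensions the basic restriction comes from the Perron--Frobenius theorem. The peripheral spectrum of a non-negative matrix is \emph{cyclic}: together with $re^{i\theta}$, it contains $re^{im\theta}$ for every $m\in\Z$. The question whether this persists in infinite dimensions goes back to the 1960s.

\begin{prob}\label{p:cyclic}
Does every positive operator on a Banach lattice have cyclic peripheral spectrum?
\end{prob}

H.P.~Lotz \cite{Lotz} and H.-J.~Krieger \cite{Krieger} gave an affirmative answer when $(\mu-r(T))(\mu-T)^{-1}$ stays bounded as $\mu$ decreases to the spectral radius~$r(T)$, and E.~Scheffold \cite{Scheffold} did so for lattice homomorphisms; see \cite[Section~V.4]{Schaefer}. Further sufficient growth conditions were found by J.~Gl\"uck \cite{G1,G2}, whose papers also describe the history of the problem. The analogous theorems for positive semigroups (\cite{Greiner}, \cite[C-III]{Nagel}), for dominated operators \cite{RW} and for eventually positive operators \cite{G3} carry growth assumptions as well.

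A second classical question concerns the smallest possible spectrum.

\begin{prob}[Huijsmans--de Pagter]\label{p:HdP}
If $T$ is a positive operator on a Banach lattice and $\sigma(T)=\{1\}$, must $T\geq I$?
\end{prob}

The answer is affirmative for lattice homomorphisms \cite{SWA}, in finite dimensions and under a growth condition on~$\|T^{-n}\|$ \cite{Zhang}, and when $n\|(T-I)^n\|^{1/n}\to0$ \cite{Drnovsek}. We know of no earlier solution of either problem in general. We will show that the answer to Problem~\ref{p:cyclic} is affirmative and the answer to Problem~\ref{p:HdP} is negative.

Sections~\ref{s:radius} and~\ref{s:cyclic} deal with Problem~\ref{p:cyclic}. Suppose that $r(T)=1$. As in the classical proofs, we enlarge the lattice to obtain an eigenvector $z$ for a peripheral spectral value, so that $T|z|\geq|z|$. Growth conditions have served to turn this inequality into an equality in a quotient lattice. We keep the defect $T|z|-|z|$ instead, and split the lattice into the band where it is small relative to~$|z|$ and the band where it is large. The first band is controlled by interpolation between the given norm and the order unit norm of~$|z|$, and the second one by the spectral radius (Proposition~\ref{p:key}). This gives cyclicity, together with a domination theorem (Theorem~\ref{t:cyclic}). It also applies to eventually positive operators (Corollary~\ref{c:eventually}) and to generators of positive semigroups (Theorem~\ref{t:semigroup}).

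Section~\ref{s:HdP}, which can be read independently, contains the counterexample to Problem~\ref{p:HdP}. It is a compact perturbation of the identity on $\ell_p$ or~$c_0$, and on $\ell_1$ it can be taken to be a stochastic matrix (Theorem~\ref{t:HdP}).

In Section~\ref{s:free} we return to positive extensions. The estimate behind cyclicity shows that the spectrum of a positive operator with spectral radius~$1$ either contains the unit circle or has at most quadratic contact with it (Theorem~\ref{t:disc}). By means of $FBL[E]$ we prove that the resulting condition describes exactly the operators which have a positive extension of the second kind (Theorem~\ref{t:extension}).

\subsection*{Terminology}
Banach spaces and Banach lattices are real, and operators are linear and bounded unless stated otherwise. The spectrum $\sigma(T)$ and the spectral radius $r(T)$ refer to the complexification. We write $\T$ for the unit circle, $D(a,\rho)$ for the open disc with centre~$a$ and radius~$\rho$, and $\per(T):=\sigma(T)\cap r(T)\T$.

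The complexification $X_\C$ of a Banach lattice~$X$ has the norm $\|z\|=\|\,|z|\,\|$, see \cite[Section~II.11]{Schaefer}. Each operator $W$ on~$X_\C$ can be written uniquely as $\re W+i\im W$, where $\re W$ and $\im W$ are operators on~$X$; their norms on~$X$ are at most~$\|W\|$. We call $W$ \emph{positive} if $W(X_+)\sub X_+$.

The \emph{centre} $Z(X)$ consists of the operators $D$ on~$X$ such that $-cI\leq D\leq cI$ for some~$c$. We need the following standard facts (see \cite[Section~2.3]{AB} and \cite[Section~3.1]{MN}).
\begin{enumerate}
\item[(Z1)] As a unital algebra and as a Banach lattice, $Z(X)$ can be identified with a space $C(\Omega)$, where $\Omega$ is compact. A complex continuous function $U$ on~$\Omega$ acts on $X_\C$ with norm at most $\|U\|_\infty$.
\item[(Z2)] For $e\in X_+$, the map $D\mapsto De$ is a lattice homomorphism from $Z(X)$ to~$X$. If $X$ is Dedekind complete, it maps $[0,I]$ onto $[0,e]$.
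\end{enumerate}

\section{A lower bound for the spectral radius}\label{s:radius}

In this section $X$ is a Dedekind complete Banach lattice. For $e\in X_+$ we denote by $X_e$ the ideal generated by~$e$, with the norm $\|x\|_e:=\inf\{c>0:|x|\leq ce\}$. The first lemma is an instance of the real interpolation method \cite[Chapter~3]{BL}.

\begin{lem}\label{l:interpolation}
Let $e\in X_+$ with $\|e\|=1$. There is a norm $\tn{\cdot}$ on $X_e$ such that:
\begin{enumerate}
\item[(i)] $\|x\|\leq\tn{x}\leq\|x\|_e$ for all $x\in X_e$.
\item[(ii)] If $\alpha,\beta>0$ and a linear map $A:X_e\to X_e$ satisfies $\|Ax\|\leq\alpha\|x\|$ and $\|Ax\|_e\leq\beta\|x\|_e$ for all $x\in X_e$, then its operator norm for $\tn{\cdot}$ satisfies $\tn{A}\leq\sqrt{\alpha\beta}$.
\end{enumerate}
\end{lem}
\begin{proof}
For $x\in X_e$ and $t>0$ put
$$
	K(t,x):=\inf_{y\in X_e}\big(\|y\|+t\|x-y\|_e\big),
	\qquad
	\tn{x}:=\sup_{t>0}t^{-1/2}K(t,x).
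$$
Since $\|\cdot\|\leq\|\cdot\|_e$, we have $K(1,x)\geq\|x\|$ and $K(t,x)\leq\min\{1,t\}\|x\|_e$, which gives~(i). In the situation of~(ii),
$K(t,Ax)\leq\alpha K(t\beta/\alpha,x)\leq\sqrt{\alpha\beta t}\,\tn{x}$.
\end{proof}

For $M\geq1$ we write
$$
	c(M):=\frac{\log 2}{400M\log(20M)}.
$$
The last step of the next proof is modelled on the logarithmic convexity of the spectral radius of non-negative matrices \cite{Kingman}.

\begin{prop}\label{p:key}
Let $B$ and $H$ be positive operators on~$X$, let $e\in X_+$ be non-zero and let $L,M\geq1$. Suppose that
$$
	\|B\|\leq M,\qquad \|B-H\|\leq\frac1{200},\qquad He\leq L(Be-e).
$$
Then $r(B)\geq\exp(c(M)/L)$.
\end{prop}
\begin{proof}
We may assume that $\|e\|=1$. Note that $Be\geq e$, because $He\geq0$. Set
$$
	\eta:=\frac1{200LM},\qquad u:=1+\eta,\qquad t:=\frac1{20M},\qquad \delta:=\frac{\log2}{\log(20M)},
$$
so that $t^{-\delta}=2$. Let $P_1$ be the projection onto the band generated by $(Be-ue)^+$ and let $P_0:=I-P_1$. Then
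\begin{equation}\label{eqn:bands}
	0\leq P_0(Be-e)\leq\eta e
	\quad\mbox{and}\quad
	uP_1e\leq P_1Be.
\end{equation}
By (Z2) there are $D_0,D_1\in[0,I]$ with $D_0P_0Be=P_0e$ and $D_1P_1Be=uP_1e$. The positive operators $S_0:=D_0P_0B$ and $S_1:=u^{-1}D_1P_1B$ satisfy
\begin{equation}\label{eqn:S}
	(S_0+S_1)e=e
	\quad\mbox{and}\quad
	S_0+uS_1\leq B.
\end{equation}
In particular, $S_0$ and $S_1$ leave $X_e$ invariant and are contractions for~$\|\cdot\|_e$.

{\em Claim.} For the norm of Lemma~\ref{l:interpolation} we have $\tn{S_0+tS_1}\leq\frac14$.

Indeed, consider the positive operator $V:=D_0P_0H$. We have $\|V\|\leq\|H\|\leq2M$ and, by~\eqref{eqn:bands},
$$
	Ve\leq LP_0(Be-e)\leq L\eta e=\frac{e}{200M}.
$$
Hence $V$ leaves $X_e$ invariant and $\tn{V}\leq\frac1{10}$. The operator $S_0-V=D_0P_0(B-H)$ has norm at most $\frac1{200}$ for $\|\cdot\|$ and at most~$2$ for $\|\cdot\|_e$, so $\tn{S_0-V}\leq\frac1{10}$. Finally, $\|S_1\|\leq M$ gives $\tn{tS_1}\leq t\sqrt M\leq\frac1{20}$. The claim follows by adding these three estimates.

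Now fix $n\in\Nat$. For $0\leq j\leq n$, let $W_j\geq0$ be the sum of all products of $n$ factors from $\{S_0,S_1\}$ in which $S_1$ occurs exactly $j$ times. Thus $(S_0+sS_1)^n=\sum_js^jW_j$ for every scalar~$s$. Since $t<1<u$, we have $1\leq t^{j-\delta n}+u^{j-\delta n}$ for every~$j$. Together with~\eqref{eqn:S}, this yields
\begin{align*}
	e=\sum_{j=0}^nW_je
	&\leq t^{-\delta n}(S_0+tS_1)^ne+u^{-\delta n}(S_0+uS_1)^ne\\
	&\leq 2^n(S_0+tS_1)^ne+u^{-\delta n}B^ne.
\end{align*}
By the claim and Lemma~\ref{l:interpolation}(i), $\|(S_0+tS_1)^ne\|\leq4^{-n}$. Therefore
$$
	1\leq2^{-n}+u^{-\delta n}\|B^n\|
	\quad\mbox{for all }n\in\Nat.
$$
It follows that $r(B)\geq u^\delta\geq\exp(\delta\eta/2)=\exp(c(M)/L)$.
\end{proof}

\section{Cyclicity of the peripheral spectrum}\label{s:cyclic}

Let $X$ be an arbitrary Banach lattice. To treat operators and semigroups at the same time, we work with sequences that behave like the Fourier coefficients of a positive measure on~$\T$.

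\begin{defn}
A sequence $(B_n)_{n\in\Z}$ of operators on $X_\C$ is a \emph{Herglotz sequence} if $\sum_na_nB_n$ is a positive operator whenever $\sum_na_n\zeta^n$ is a trigonometric polynomial which is non-negative on~$\T$.
\end{defn}

For instance, $(w^nR)$ is a Herglotz sequence if $R$ is positive and $w\in\T$. Sums of Herglotz sequences are clearly Herglotz sequences.

\begin{lem}\label{l:herglotz}
Let $(B_n)$ and $(B'_n)$ be Herglotz sequences and let $m\in\Z$.
\begin{enumerate}
\item[(i)] $(B_nB'_n)$ is a Herglotz sequence.
\item[(ii)] $B_0$ is positive, $\re B_m$ and $\im B_m$ lie between $-B_0$ and~$B_0$, and $B_{-m}=\re B_m-i\im B_m$.
\item[(iii)] $B_0-\re B_m\leq m^2(B_0-\re B_1)$.
\item[(iv)] $r(B_{-m})=r(B_m)\leq r(B_0)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i): Let $\sum_na_n\zeta^n$ be non-negative on~$\T$, and let $\sum_lf_l\zeta^l$ be the Fej\'er kernel of order~$k$, so that $f_l=(1-\frac{|l|}{k+1})^+$. For every $w\in\T$ the operator
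$$
	\Big(\sum_na_nw^nB_n\Big)\Big(\sum_lf_lw^{-l}B'_l\Big)
$$
is a product of two positive operators. Averaging over~$w$ shows that $\sum_na_nf_nB_nB'_n$ is positive. Now let $k\to\infty$.

(ii): Apply the definition to $1$, $1\pm\re\zeta^m$ and $1\pm\im\zeta^m$. We find that $B_0$ is positive and that $\frac12(B_m+B_{-m})$ and $\frac1{2i}(B_m-B_{-m})$ are real operators lying between $-B_0$ and~$B_0$. They must be $\re B_m$ and $\im B_m$.

(iii): The polynomial $m^2(1-\re\zeta)-(1-\re\zeta^m)$ is non-negative on~$\T$, since $|1-\zeta^m|\leq|m|\,|1-\zeta|$.

(iv): By (i), $(B_n^k)_n$ is a Herglotz sequence for each $k\in\Nat$. Hence (ii) gives $\|B_{-m}^k\|=\|B_m^k\|\leq4\|B_0^k\|$.
\end{proof}

We also need the signum operator of a complex vector, a familiar tool in Perron--Frobenius theory (cf. \cite[Section~V.4]{Schaefer}).

\begin{lem}\label{l:signum}
Suppose that $X$ is Dedekind complete and let $z\in X_\C$. There is a Herglotz sequence of contractions $(U_n)$ such that $U_0=I$, $U_1|z|=z$ and $U_{-1}z=|z|$.
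\end{lem}
\begin{proof}
Put $e:=|z|$. By (Z1) and (Z2), $z=De$ for some complex continuous function $D$ on~$\Omega$. The complexification of a lattice homomorphism preserves moduli, so $|D|e=e$. The function $U:=D/(|D|\vee1)$ satisfies $|U|\leq1$ and
$$
	|z-Ue|=|D-U|e=(|D|-1)^+e=(|D|e-e)^+=0.
$$
Thus $Ue=z$. Consequently $|U|e=e$ and $\overline Uz=|U|^2e=e$. Define $U_n:=U^n$ and $U_{-n}:=\overline U^{\,n}$ for $n\geq0$. If $p(\zeta)=\sum_na_n\zeta^n$ is non-negative on~$\T$, then $\sum_na_nU_n$ is the composition of $U$ with the harmonic extension of $p$ to the closed unit disc, and so it is a non-negative function.
\end{proof}

\begin{prop}\label{p:gap}
Let $(A_n)$ and $(B_n-A_n)$ be Herglotz sequences with $\varrho:=r(A_1)>0$. Let $m\geq1$ be an integer and let $M\geq1$. If $\|B_0\|\leq M\varrho$ and $\|B_m\|\leq\varrho/200$, then
$$
	r(B_0)\geq\varrho\,\exp\Big(\frac{c(M)}{2m^2}\Big).
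$$
\end{prop}
\begin{proof}
Multiplying $A_n$ and $B_n$ by $\varrho^{-1}w^n$ for a suitable $w\in\T$, we may assume that $\varrho=1$ and $1\in\sigma(A_1)$. As a boundary point of the spectrum, $1$ is an approximate eigenvalue of~$A_1$.

Consider the Dedekind complete Banach lattice $Y:=(\ell_\infty(X)/c_0(X))^{**}$. Every operator on $X_\C$ induces an operator on~$Y_\C$, by acting coordinatewise and passing to the second adjoint. This correspondence is an isometric algebra homomorphism which preserves positivity. It therefore preserves spectral radii and Herglotz sequences, and it turns approximate eigenvalues into eigenvalues. Replacing $X$ by~$Y$, we may assume that $X$ is Dedekind complete and that $A_1z=z$ for some non-zero $z\in X_\C$.

Let $e:=|z|$ and let $(U_n)$ be as in Lemma~\ref{l:signum}. The reflected sequence $(U_{-n})$ is also a Herglotz sequence. By Lemma~\ref{l:herglotz}(i), so are
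$$
	F_n:=U_{-n}A_nU_n
	\quad\mbox{and}\quad
	G_n:=U_{-n}(B_n-A_n)U_n.
$$
We have $F_0=A_0$, $G_0=B_0-A_0$ and $F_1e=e$. In particular, $A_0e\geq(\re F_1)e=e$. Define
$$
	H:=B_0-\re(U_{-m}B_mU_m)=(F_0-\re F_m)+(G_0-\re G_m).
$$
Then $\|B_0-H\|\leq\|B_m\|\leq\frac1{200}$. By parts (ii) and (iii) of Lemma~\ref{l:herglotz}, $H$ is positive and
$$
	He\leq m^2(A_0e-e)+2(B_0e-A_0e)\leq2m^2(B_0e-e).
$$
The conclusion follows from Proposition~\ref{p:key} with $B=B_0$ and $L=2m^2$.
\end{proof}

\begin{cor}\label{c:radii}
Let $(A_n)$ and $(B_n-A_n)$ be Herglotz sequences with $r(A_1)\geq r(B_0)$. Then $r(B_m)=r(A_1)$ for every $m\in\Z$.
\end{cor}
\begin{proof}
Put $\varrho:=r(A_1)$. In view of Lemma~\ref{l:herglotz}(iv), it is enough to show that $r(B_m)\geq\varrho$ for $m\geq1$. Suppose that $r(B_m)<\varrho$ and choose $k\in\Nat$ with $\|B_m^k\|\leq\varrho^k/200$. By Lemma~\ref{l:herglotz}(i), both $A_n^k$ and
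$$
	B_n^k-A_n^k=\sum_{j=0}^{k-1}B_n^j(B_n-A_n)A_n^{k-1-j}
$$
form Herglotz sequences. Applying Proposition~\ref{p:gap} to $(A_n^k)$ and $(B_n^k)$, with $M$ large enough, we get $r(B_0)^k>\varrho^k$. This contradicts the hypothesis.
\end{proof}

We can now solve Problem~\ref{p:cyclic}.

\begin{thm}\label{t:cyclic}
The peripheral spectrum of every positive operator $T$ on a Banach lattice is cyclic. More generally, if $0\leq S\leq T$ and $r(T)e^{i\theta}\in\sigma(S)$, then
$$
	r(T)e^{im\theta}\in\sigma(T)\quad\mbox{for every }m\in\Z.
$$
\end{thm}
\begin{proof}
The first assertion is the case $S=T$ of the second. There is nothing to prove if $r(T)=0$, so we assume that $r(T)=1$. Let
$$
	A_n:=I+e^{-in\theta}S
	\quad\mbox{and}\quad
	B_n:=I+e^{-in\theta}T.
$$
Then $(A_n)$ and $(B_n-A_n)$ are Herglotz sequences, and $r(A_1)\geq2\geq r(B_0)$. Given $m\in\Z$, Corollary~\ref{c:radii} yields $r(B_m)\geq2$. So there is $\lambda\in\sigma(T)$ with $|1+e^{-im\theta}\lambda|\geq2$. Since $|\lambda|\leq1$, this forces $\lambda=e^{im\theta}$.
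\end{proof}

\begin{cor}\label{c:eventually}
Let $T$ be an operator on a Banach lattice such that $T^k$ and $T^{k+1}$ are positive for some $k\in\Nat$. Then $\per(T)$ is cyclic.
\end{cor}
\begin{proof}
Assume that $r(T)=1$ and $e^{i\theta}\in\sigma(T)$, and repeat the previous proof with $A_n=B_n=T^k+e^{-in\theta}T^{k+1}$.
\end{proof}

For a closed, possibly unbounded, operator~$A$ we write $R(\mu,A):=(\mu-A)^{-1}$ and $s(A):=\sup\{\re\lambda:\lambda\in\sigma(A)\}$. The next theorem applies to the generator of any positive $C_0$-semigroup, as long as its spectrum is non-empty. The use of Bernstein's theorem for positive resolvents follows \cite{Arendt}.

\begin{thm}\label{t:semigroup}
Let $A$ be a closed operator on $X_\C$ such that $s:=s(A)$ is finite and $R(\mu,A)$ is positive for all sufficiently large real~$\mu$. If $\beta\in\mathbb R$ and $s+i\beta\in\sigma(A)$, then $s+im\beta\in\sigma(A)$ for every $m\in\Z$.
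\end{thm}
\begin{proof}
Choose $\omega\geq s$ such that $R(\mu,A)$ is positive for $\mu>\omega$. Let $x\in X_+$ and $x^*\in(X^*)_+$. The function $f(\mu):=x^*(R(\mu,A)x)$ is holomorphic for $\re\mu>\omega$, and
$$
	(-1)^kf^{(k)}(\mu)=k!\,x^*(R(\mu,A)^{k+1}x)\geq0
	\quad\mbox{for all }\mu>\omega\mbox{ and }k\geq0.
$$
By Bernstein's theorem on completely monotone functions, there is a positive measure $\nu$ on $[0,\infty)$ such that $f(\mu)=\int e^{-\mu t}\,d\nu(t)$ for $\mu>\omega$. By analytic continuation, this formula holds whenever $\re\mu>\omega$.

Fix a real number $\mu>\omega$ and put $B_n:=R(\mu+in\beta,A)$. If $p(\zeta)=\sum_na_n\zeta^n$ is non-negative on~$\T$, then
$$
	x^*\Big(\sum_na_nB_nx\Big)=\int p(e^{-i\beta t})e^{-\mu t}\,d\nu(t)\geq0.
$$
As $x$ and $x^*$ were arbitrary, $(B_n)$ is a Herglotz sequence. By the spectral mapping theorem for resolvents,
$$
	r(B_n)=\frac1{{\rm dist}(\mu+in\beta,\sigma(A))}\leq\frac1{\mu-s},
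$$
with equality if and only if $s+in\beta\in\sigma(A)$. Equality holds for $n=1$. By Corollary~\ref{c:radii} with $A_n=B_n$, it holds for every~$n$.
\end{proof}

\section{A positive operator with spectrum $\{1\}$}\label{s:HdP}

The counterexample to Problem~\ref{p:HdP} will be a limit of finite matrices with non-negative off-diagonal entries. Each matrix is a corner of the next one, and the spectra shrink to a point. The possibility of shrinking the spectrum by enlarging the matrix rests on the following lemma. Power series with such sign conditions appear in the non-negative inverse eigenvalue problem \cite{KOR}. Our proof removes zeros in the manner of Weierstrass' elementary factors and then uses Borel summation.

\begin{lem}\label{l:zeros}
Let $q$ be a real polynomial of degree at most~$n$, with $q(0)=1$ and without zeros in the closed unit disc. Then there is a polynomial $G$ with non-negative coefficients such that $q(v)-v^{n+1}G(v)$ has no zeros in
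$$
	\Lambda:=\{v\in\C:\,|v|\leq10,\ \re v\leq9/10\}.
$$
\end{lem}
\begin{proof}
Choose $R>1$ such that $q$ has no zeros in $\{|v|\leq R\}$. By Rouch\'e's theorem, for a small enough $\eta>0$ the polynomial $(1-v)q(v)-\eta v^{n+1}$ has exactly one zero $v_0$ in that disc, counting multiplicities, and $|v_0-1|<1/10$. By uniqueness $v_0$ is real. Thus
$$
	(1-v)q(v)-\eta v^{n+1}=(1-v/v_0)\,q_1(v),
$$
where $q_1$ is a real polynomial with $q_1(0)=1$ and without zeros in $\{|v|\leq R\}$.

Let $\psi_l$ be the Taylor polynomial of order~$l$ of the branch of $\log q_1$ which vanishes at~$0$. The entire function
$$
	h_l(v):=(1-v/v_0)\big(e^{\psi_l(v)}-q_1(v)\big)
$$
has real Taylor coefficients and is divisible by~$v^{l+1}$. Moreover, $h_l\to0$ uniformly on $\{|v|\leq R\}$ as $l\to\infty$. By Cauchy's estimates we can fix $l\geq n$ such that the absolute values of the Taylor coefficients of $h_l$ add up to at most~$\eta$. Put
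$$
	g(v):=\frac{\eta-v^{-n-1}h_l(v)}{1-v}.
$$
Each Taylor coefficient $g_j$ of $g$ at~$0$ equals $\eta$ minus a sum of coefficients of~$h_l$, so $g_j\geq0$. Furthermore,
\begin{equation}\label{eqn:zerofree}
	q(v)-v^{n+1}g(v)=\frac{(1-v/v_0)\,e^{\psi_l(v)}}{1-v}.
\end{equation}
Since neither $1$ nor $v_0$ belongs to the compact set~$\Lambda$, the function~\eqref{eqn:zerofree} is bounded away from zero there. So it suffices to approximate~$g$, uniformly on~$\Lambda$, by polynomials with non-negative coefficients.

For $s>0$ and $j\geq0$ let $\pi_j(s):=e^{-s}\sum_{i>j}s^i/i!$. Then $0\leq\pi_j(s)\leq1$, and $\pi_j(s)\to1$ as $s\to\infty$. Changing the order of summation, we see that
$$
	\sum_{j\geq0}\pi_j(s)v^j=\frac{1-e^{s(v-1)}}{1-v}
$$
is an entire function, which tends to $1/(1-v)$ uniformly on $\Lambda$ as $s\to\infty$. Write $g(v)=\gamma/(1-v)+\sum_jk_jv^j$, where $\gamma$ is a constant and the last series is entire. By dominated convergence, $\sum_j\pi_j(s)k_jv^j\to\sum_jk_jv^j$ uniformly on~$\Lambda$. Hence the entire functions $\sum_j\pi_j(s)g_jv^j$ converge to $g$ uniformly on~$\Lambda$. Their Taylor polynomials give the required approximation.
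\end{proof}

\begin{lem}\label{l:shrink}
Let $d>0$ and $d':=\frac23d$. Let $p$ be a monic real polynomial whose zeros lie in $D(-d,\frac23d)$. Then there are $k\geq1$ and $\gamma_1,\dots,\gamma_k\geq0$ such that the zeros of
$$
	\tilde p(z):=(z+d)^kp(z)-\sum_{i=1}^k\gamma_i(z+d)^{k-i}
$$
lie in $D(-d',\frac23d')$.
\end{lem}
\begin{proof}
Let $z_1,\dots,z_n$ be the zeros of~$p$. Since $|z_j+d|<d'$, Lemma~\ref{l:zeros} applies to $q(v):=\prod_{j=1}^n(1-(z_j+d)v/d')$. Write the resulting polynomial as $G(v)=\sum_{i=1}^k\beta_iv^{i-1}$ and put $\gamma_i:=\beta_i(d')^{n+i}$. For $z\neq-d$ and $v:=d'/(z+d)$ we have
$$
	\tilde p(z)=(z+d)^{n+k}\big(q(v)-v^{n+1}G(v)\big).
$$
Let $z$ be a zero of $\tilde p$ and put $w:=(z+d)/d'$. Then $w=0$ or $1/w\notin\Lambda$. This means that $|w|<\frac1{10}$ or $|w-\frac59|<\frac59$. In both cases $|w-\frac12|<\frac23$, and it remains to note that $z+d'=d'(w-\frac12)$.
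\end{proof}

We denote by $(e_j)_{j\geq1}$ the unit vector basis. A positive operator on $\ell_1$ is \emph{stochastic} if every column of its matrix has sum~$1$.

\begin{thm}\label{t:HdP}
Let $X$ be $c_0$ or $\ell_p$ with $1\leq p<\infty$. There is a positive operator $T$ on~$X$ such that $\sigma(T)=\{1\}$, $T-I$ is compact and $Te_1\wedge e_1=0$. In particular, $T\not\geq I$. If $X=\ell_1$, then $T$ can be chosen to be stochastic.
\end{thm}
\begin{proof}
Start with $p_0:=1$ and $p_1(z):=z+1$, and apply Lemma~\ref{l:shrink} successively with $d=1,\frac23,(\frac23)^2,\dots$, beginning with~$p_1$. The passage from $p$ to $\tilde p$ consists of $k$ steps of the form $f\mapsto(z+d)f-\gamma_i$. We thus obtain numbers $d_j\in(0,1]$ and $c_j\geq0$, with $d_1=1$, $c_1=0$ and $d_j\to0$, and integers $1=n_0<n_1<\cdots$, such that the polynomials
\begin{equation}\label{eqn:recursion}
	p_j(z)=(z+d_j)p_{j-1}(z)-c_j\qquad(j\geq1)
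\end{equation}
have the following property:
\begin{equation}\label{eqn:small}
	\mbox{all zeros of $p_{n_k}$ lie in }D\big(-(\tfrac23)^k,(\tfrac23)^{k+1}\big).
\end{equation}

By~\eqref{eqn:small}, the monic polynomial $p_{n_k}$ has no zeros in $[0,\infty)$, so $p_{n_k}(0)>0$. By~\eqref{eqn:recursion}, if some $p_j(0)$ were non-positive, then all the later ones would be as well. Hence $p_j(0)>0$ for every~$j$. The numbers
$$
	a_j:=\frac{p_j(0)}{p_{j-1}(0)}>0
	\quad\mbox{and}\quad
	b_j:=\frac{c_j}{p_{j-1}(0)}\geq0
$$
satisfy $a_j+b_j=d_j$. Let $\tau:=1$ if $X=\ell_1$ and $\tau:=2$ otherwise, and define
$$
	Ne_j:=-d_je_j+\tau a_je_{j+1}+\tau^{1-j}b_je_1\qquad(j\geq1).
$$
The first two terms give a diagonal operator and a weighted shift, both with weights tending to~$0$. The third gives an operator of rank at most one, because $\sum_j\tau^{1-j}b_je_j^*$ converges in the norm of~$X^*$. Therefore $N$ is a compact operator on~$X$ and $\|N-P_nNP_n\|\to0$, where $P_n$ is the projection onto the first $n$ coordinates. The operator $T:=I+N$ is positive, $Te_1=\tau e_2$, and $T$ is stochastic when $X=\ell_1$.

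It remains to show that $\sigma(N)=\{0\}$. The vectors $f_j:=\tau^{j-1}p_{j-1}(0)e_j$ satisfy
$$
	Nf_j=-d_jf_j+f_{j+1}+c_jf_1.
$$
Expanding along the last column, we see that the characteristic polynomials of the upper left corners of this matrix obey the recursion~\eqref{eqn:recursion}. So $\sigma(P_nNP_n)$ consists of $0$ and the zeros of~$p_n$. By~\eqref{eqn:small}, the operators $N_k:=P_{n_k}NP_{n_k}$ satisfy $r(N_k)\to0$.

Suppose that $0\neq\lambda\in\sigma(N)$. Since $N$ is compact, there is a closed disc centred at $\lambda$ which contains neither $0$ nor any other point of~$\sigma(N)$. Let $\Gamma$ be its boundary. For large~$k$ we have $\int_\Gamma(z-N_k)^{-1}dz=0$, and letting $k\to\infty$ we get $\int_\Gamma(z-N)^{-1}dz=0$. This is impossible, because the Riesz projection of $N$ at $\lambda$ is non-zero.
\end{proof}

\section{An application to positive extensions and free Banach lattices}\label{s:free}

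For $0<a<1$ we write $\Delta_a:=\{\lambda\in\C:|\lambda-a|\leq1-a\}$. This disc lies in the closed unit disc and meets $\T$ only at~$1$. Expanding the squares, we find that
\begin{equation}\label{eqn:disc}
	\lambda\in\Delta_a\iff a|1-\lambda|^2\leq(1-a)(1-|\lambda|^2).
\end{equation}
The dependence on $m$ in Proposition~\ref{p:gap} gives information about the spectrum inside the unit circle.

\begin{thm}\label{t:disc}
Let $T$ be a positive operator on a Banach lattice with $r(T)=1$.
\begin{enumerate}
\item[(i)] Either $\per(T)=\T$, or $\per(T)$ is a finite union of finite subgroups of~$\T$.
\item[(ii)] If $\per(T)=\{1\}$, then $\sigma(T)\sub\Delta_a$ for some $0<a<1$.
\end{enumerate}
\end{thm}
\begin{proof}
(i): By Theorem~\ref{t:cyclic}, the closed set $\per(T)$ is a union of subgroups of~$\T$. If it is not~$\T$, it misses an arc, and only finitely many subgroups, all of them finite, miss a given arc.

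(ii): Let $\Gamma:=\{w\in\T:\re w\leq0\}$ and $C_w:=\frac12(I+wT)$. For $w\in\Gamma$ we have $r(C_w)<1$. Hence each point of $\Gamma$ has a neighbourhood on which $\|C_w^j\|\leq\frac12$ for some fixed~$j$. By compactness, taking a suitable common multiple of finitely many such exponents, we find $k\in\Nat$ with
$$
	\|C_w^k\|\leq\frac1{400}\quad\mbox{for all }w\in\Gamma.
$$
Put $M:=2\|C_1^k\|\geq2$.

Let $\lambda=\rho e^{i\theta}\in\sigma(T)$, where $0\leq\rho\leq1$ and $0<|\theta|\leq\pi$. The Herglotz sequence $B_n:=2^{-k}(I+e^{-in\theta}T)^k$ satisfies $r(B_0)=1$ and $\varrho:=r(B_1)\geq(\frac{1+\rho}2)^k$. Thus
\begin{equation}\label{eqn:upper}
	\log\frac1\varrho\leq k\log\frac2{1+\rho}\leq k(1-\rho).
\end{equation}
Let $m$ be the least integer with $m|\theta|\geq\pi/2$. Then $m|\theta|<3\pi/2<5$ and $e^{-im\theta}\in\Gamma$, so $\|B_m\|\leq\frac1{400}$. If $\varrho\geq\frac12$, Proposition~\ref{p:gap} with $A_n=B_n$ gives
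$$
	\log\frac1\varrho\geq\frac{c(M)}{2m^2}\geq\frac{c(M)}{50}\,\theta^2.
$$
If $\varrho<\frac12$, then $\log(1/\varrho)>\log2>\theta^2/15$. By~\eqref{eqn:upper}, there is a constant~$C$, independent of~$\lambda$, such that $\theta^2\leq C(1-\rho)$. This also holds when $\theta=0$. Hence every $\lambda\in\sigma(T)$ satisfies
$$
	|1-\lambda|^2=(1-\rho)^2+2\rho(1-\cos\theta)\leq(1-\rho)+\theta^2\leq(1+C)(1-|\lambda|^2).
$$
By~\eqref{eqn:disc}, we can take $a:=1/(2+C)$.
\end{proof}

Let $S$ be an operator on a Banach space~$E$. A \emph{positive extension} of $S$ is a positive operator $T$ on a Banach lattice~$X$ such that $TJ=JS$ for some isomorphic embedding $J:E\to X$. In this case $r(f(S))\leq r(f(T))$ for every real polynomial~$f$, by the spectral radius formula.

We recall the universal property of the free Banach lattice \cite[Section~2]{ART}. There is a linear isometry $\phi_E:E\to FBL[E]$ such that, for every operator $V$ from $E$ to a Banach lattice~$X$, there is a unique lattice homomorphism $\hat V:FBL[E]\to X$ with $\hat V\phi_E=V$, and $\|\hat V\|=\|V\|$. Given an operator $R$ on~$E$, let $\overline R$ be the lattice homomorphism on $FBL[E]$ obtained from $V=\phi_ER$. By uniqueness, $\overline R^{\,n}=\overline{R^n}$. So $\|\overline R^{\,n}\|=\|R^n\|$ for all~$n$, and $r(\overline R)=r(R)$.

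\begin{thm}\label{t:extension}
Let $S$ be an operator on a Banach space $E$ with $r(S)=1$.
\begin{enumerate}
\item[(i)] $S$ has a positive extension $T$ with $\per(T)=\{1\}$ if and only if $\sigma(S)\sub\Delta_a$ for some $0<a<1$.
\item[(ii)] $S$ has a positive extension $T$ with $r(T)=1$ and $\per(T)\neq\T$ if and only if $\sigma(S^d)\sub\Delta_a$ for some integer $d\geq1$ and some $0<a<1$.
\end{enumerate}
The extension can be taken on $FBL[E]$ in case {\rm (i)}, and on the direct sum of $d$ copies of $FBL[E]$ in case~{\rm (ii)}.
\end{thm}
\begin{proof}
Let $T$ be an extension as in (i) or~(ii). By Theorem~\ref{t:disc}(i), $\per(T^d)=\{1\}$ for some $d\geq1$, and in case (i) we take $d=1$. Theorem~\ref{t:disc}(ii) provides $0<a<1$ such that
$$
	r(S^d-aI)\leq r(T^d-aI)\leq1-a.
$$
That is, $\sigma(S^d)\sub\Delta_a$.

Conversely, suppose that $\sigma(S^d)\sub\Delta_a$. Let $R:=S^d-aI$ and $T_0:=aI+\overline R$. Then $T_0$ is a positive operator on $FBL[E]$ and $T_0\phi_E=\phi_ES^d$. Since $r(\overline R)=r(R)\leq1-a$, we have $\sigma(T_0)\sub\Delta_a$. On the direct sum of $d$ copies of $FBL[E]$ define
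$$
	T(f_1,\dots,f_d):=(f_2,\dots,f_d,T_0f_1),
$$
and let $Jx:=(\phi_Ex,\phi_ESx,\dots,\phi_ES^{d-1}x)$ for $x\in E$. Then $T$ is positive, $J$ is an isomorphic embedding and $TJ=JS$. In particular, $r(T)\geq1$. As $T^d$ acts as $T_0$ in each coordinate, $\sigma(T^d)\sub\Delta_a$. It follows that $r(T)=1$ and that $\per(T)$ consists of $d$-th roots of unity. This proves both (i) and~(ii).
\end{proof}

\begin{cor}\label{c:example}
There is a contraction $S$ on $\ell_2$, with $S-I$ compact and $\per(S)=\{1\}$, such that every positive extension of $S$ with spectral radius~$1$ has the whole unit circle in its spectrum.
\end{cor}
\begin{proof}
Write $\ell_2$ as an orthogonal sum of planes, and let $S$ act on the $n$-th plane as $1-8^{-n}$ times the rotation by the angle~$2^{-n}$. Its spectrum consists of~$1$, the numbers $\lambda_n:=(1-8^{-n})e^{i2^{-n}}$ and their conjugates. For fixed~$d$ we have $|1-\lambda_n^d|^2\sim d^24^{-n}$ and $1-|\lambda_n|^{2d}\sim2d\,8^{-n}$ as $n\to\infty$. By~\eqref{eqn:disc}, no disc $\Delta_a$ contains $\sigma(S^d)$, and Theorem~\ref{t:extension}(ii) applies.
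\end{proof}

We leave open whether the extension in Theorem~\ref{t:extension}(ii) can always be chosen so that $\per(T)$ is the smallest cyclic set containing $\per(S)$.

\begin{thebibliography}{99}

\bibitem{AB} C.D. Aliprantis and O. Burkinshaw, \emph{Positive operators}, Springer, Dordrecht, 2006.

\bibitem{Arendt} W. Arendt, \emph{Resolvent positive operators}, Proc. London Math. Soc. (3) \textbf{54} (1987), 321--349.

\bibitem{ART} A. Avil\'es, J. Rodr\'{\i}guez and P. Tradacete, \emph{The free Banach lattice generated by a Banach space}, J. Funct. Anal. \textbf{274} (2018), 2955--2977.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation spaces. An introduction}, Springer, Berlin, 1976.

\bibitem{Drnovsek} R. Drnov\v{s}ek, \emph{On positive unipotent operators on Banach lattices}, Proc. Amer. Math. Soc. \textbf{135} (2007), 3833--3836.

\bibitem{G1} J. Gl\"uck, \emph{On the peripheral spectrum of positive operators}, Positivity \textbf{20} (2016), 307--336.

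\bibitem{G3} J. Gl\"uck, \emph{Towards a Perron--Frobenius theory for eventually positive operators}, J. Math. Anal. Appl. \textbf{453} (2017), 317--337.

\bibitem{G2} J. Gl\"uck, \emph{Growth rates and the peripheral spectrum of positive operators}, Houston J. Math. \textbf{44} (2018), 847--872.

\bibitem{GK} J. Gl\"uck and P. Krokor, \emph{The spectrum of operator extensions to free Banach lattices}, preprint, arXiv:2608.11437.

\bibitem{Greiner} G. Greiner, \emph{Zur Perron-Frobenius-Theorie stark stetiger Halbgruppen}, Math. Z. \textbf{177} (1981), 401--423.

\bibitem{KOR} K.H. Kim, N.S. Ormes and F.W. Roush, \emph{The spectra of nonnegative integer matrices via formal power series}, J. Amer. Math. Soc. \textbf{13} (2000), 773--806.

\bibitem{Kingman} J.F.C. Kingman, \emph{A convexity property of positive matrices}, Quart. J. Math. Oxford (2) \textbf{12} (1961), 283--284.

\bibitem{Krieger} H.-J. Krieger, \emph{Beitr\"age zur Theorie positiver Operatoren}, Akademie-Verlag, Berlin, 1969.

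\bibitem{Lotz} H.P. Lotz, \emph{\"Uber das Spektrum positiver Operatoren}, Math. Z. \textbf{108} (1968), 15--32.

\bibitem{MN} P. Meyer-Nieberg, \emph{Banach lattices}, Springer, Berlin, 1991.

\bibitem{Nagel} R. Nagel (ed.), \emph{One-parameter semigroups of positive operators}, Lecture Notes in Math., vol. 1184, Springer, Berlin, 1986.

\bibitem{RW} F. R\"abiger and M.P.H. Wolff, \emph{Spectral and asymptotic properties of dominated operators}, J. Austral. Math. Soc. Ser. A \textbf{63} (1997), 16--31.

\bibitem{Schaefer} H.H. Schaefer, \emph{Banach lattices and positive operators}, Springer, Berlin, 1974.

\bibitem{SWA} H.H. Schaefer, M. Wolff and W. Arendt, \emph{On lattice isomorphisms with positive real spectrum and groups of positive operators}, Math. Z. \textbf{164} (1978), 115--123.

\bibitem{Scheffold} E. Scheffold, \emph{Das Spektrum von Verbandsoperatoren in Banachverb\"anden}, Math. Z. \textbf{123} (1971), 177--190.

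\bibitem{Zhang} X.-D. Zhang, \emph{On spectral properties of positive operators}, Indag. Math. (N.S.) \textbf{4} (1993), 111--127.

\end{thebibliography}

\end{document}
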